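\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}_7}
\newcommand{\gst}{g_{\mathrm{st}}}

\title{Knots of stable topological 4-genus less than one half}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct knots whose stable topological 4-genus lies strictly between zero and one half, which answers a question of Livingston in the locally flat category.
We determine the stable 4-genus of these knots exactly. The values include $2/7$ and $1/3$, and every positive integer is the denominator of the stable topological 4-genus of some knot.
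\end{abstract}
\maketitle

\section{Introduction}

The \emph{topological 4-genus} $g_4(K)$ of a knot $K$ is the least genus of an oriented, locally flat surface in the 4-ball with boundary $K$.
It is subadditive under connected sum. Writing $nK$ for the sum of $n$ copies of $K$, one can therefore define the \emph{stable topological 4-genus}
$$\gst(K)=\lim_{n\to\infty}\frac{g_4(nK)}{n}.$$
Livingston introduced this invariant, along with its smooth counterpart, and asked whether there is a knot with $0<\gst(K)<1/2$~\cite{Liv}.
Using Casson--Gordon invariants, he found knots with $1/2-\varepsilon\le\gst\le1/2$ for every $\varepsilon>0$.
Later, Baader and Lewark gave upper bounds for alternating knots~\cite{BL}, and Iltgen showed that $\gst$ is positive for all twist knots of infinite concordance order~\cite{Il}.
As far as we know, no value outside $\frac12\Z$ has been established.
We show that the answer to Livingston's question is yes in the topological category.

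\begin{thm}
\label{main}
Let $k$ and $l$ be positive integers with $l$ even, and let $N=2kl+k+l$. There is a knot $K$ such that
$$g_4(nK)\ge\frac{kl}{N}\,n$$
for all $n\ge1$, with equality whenever $N$ divides $n$. In particular, $\gst(K)=kl/N$ lies strictly between $0$ and $1/2$.
\end{thm}

Table~\ref{values} shows some of the resulting values.

\begin{table}[h]
\begin{tabular}{| c | c | c | c |}
\hline
$(k,l)$ & $N$ & $g_4(NK)$ & $\gst(K)$ \\ \hline
$(1,2)$ & 7 & 2 & $2/7$ \\ \hline
$(1,4)$ & 13 & 4 & $4/13$ \\ \hline
$(2,2)$ & 12 & 4 & $1/3$ \\ \hline
$(3,2)$ & 17 & 6 & $6/17$ \\ \hline
$(4,4)$ & 40 & 16 & $2/5$ \\ \hline
\end{tabular}
\smallskip
\caption{Some instances of Theorem~\ref{main}.}
\label{values}
\end{table}

\begin{cor}
\label{denominators}
The set of values of $\gst$ is not discrete. For every positive integer $q$, it contains a rational number whose denominator in lowest terms is $q$.
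\end{cor}

Our upper bound starts from the method by which Liechti determined the positive braid knots of maximal topological 4-genus~\cite{Lie}, building on~\cite{BFLL}.
There, a null vector of the Seifert form and a dual vector span an Alexander-trivial subgroup. Freedman's theorem turns this subgroup into a saving of genus, and the saving passes from a small model to every surface that contains it.
On its own, this method cannot get below $1/2$. It yields surfaces whose complements have fundamental group $\Z$, and such a surface of genus $g$ forces the Alexander module to have at most $2g$ generators~\cite{FL}. The module of $nK$ needs at least $n$ generators unless it is trivial.

We therefore use the method twice. Applied to Seifert forms, it gives immersed discs for sums of stevedore knots, with one double point per summand.
We then modify the stevedore knot so that the exteriors of these discs supply the null vectors and dual vectors needed to slice one \emph{further} summand at no cost.
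This second step takes place over the group ring of the solvable group $\Z[1/2]\rtimes\Z$. The use of this group for topological slicing is due to Friedl and Teichner~\cite{FT}.
The matching lower bound adapts the arguments of Casson and Gordon~\cite{CG} and Gilmer~\cite{Gi}.
We make no claim about the smooth version of Livingston's question.

\section{Discs for the stevedore knot}

All manifolds are compact, connected and oriented, and 4-manifolds are topological.
An \emph{immersed disc} is a proper, locally flat immersion whose only singularities are transverse double points in the interior.
Surfaces have normal bundles~\cite[Section~9.3]{FQ}, so they have exteriors.
We write $\Lambda=\Z[t^{\pm1}]$.

The \emph{Gram matrix} of a family of classes in $\pi_2(W)$ is the matrix of their intersection numbers in $\Z[\pi_1W]$.
A star denotes the conjugate transpose, and
$$H_r=\begin{pmatrix}0&I_r\\ I_r&0\end{pmatrix}.$$
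We use three results of Freedman~\cite{FQ}; see also~\cite{PRT} for the second.
\begin{enumerate}
\item[(F1)] A knot with trivial Alexander polynomial bounds a locally flat disc in $B^4$ whose exterior has fundamental group $\Z$.
\item[(F2)] Let $W$ be a 4-manifold with torsion-free solvable fundamental group. If $2r$ classes in $\pi_2(W)$ have Gram matrix $H_r$, then the first $r$ are represented by disjoint, locally flat spheres with trivial normal bundles and with immersed geometrically dual spheres.
\item[(F3)] A contractible 4-manifold with boundary $S^3$ is homeomorphic to $B^4$ relative to the boundary.
\end{enumerate}
The usual statement of (F2) asks for framed spheres with vanishing self-intersection numbers. Since the group has no elements of order two, every class of square zero has such a representative.

Throughout, $z$ is a fixed transcendental complex number of modulus one.
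If $H_1(W)=\Z$, we write $W_q$ for the $q$-fold cyclic cover and $e\colon H_1(W_q)\to H_1(W)=\Z$ for the projection.
The next lemma is a form of~\cite[Lemma~4]{CG}.

\begin{lem}
\label{rank}
Let $W$ be a 4-manifold with connected boundary such that $H_1(W)=\Z$ is generated by a loop in $\partial W$.
Let $\psi\colon H_1(W_q)\to U(1)$ have order a power of $7$, and set $\alpha=\psi z^e$.
Then $H_2(W_q;\C_\alpha)$ has dimension $q\chi(W)$.
\end{lem}

\begin{proof}
It suffices to show that the other homology groups vanish. This is clear in degrees $0$ and $4$.
The twisted chain complex is defined over the Laurent polynomial ring $\Z[\zeta][z^{\pm1}]$, where $\zeta\ne1$ is a root of unity of order a power of $7$.
Reduction modulo $1-\zeta$ does not increase the ranks of the differentials, so
$$\dim H_1(W_q;\C_\alpha)\le\dim H_1(W_q;\F(z)).$$
Since $H_1(W)=\Z$, multiplication by $t-1$ is surjective on the finitely generated module $H_1(W;\F[t^{\pm1}])$. This module is thus finite, and the right-hand side is zero.
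As $H_0(\partial W_q;\C_\alpha)=0$, we also get $H_1(W_q,\partial W_q;\C_\alpha)=0$. Duality settles degree $3$.
\end{proof}

\subsection{Ribbon discs}
Let $R$ be the stevedore knot $6_1$, with the chirality for which it has the Seifert matrix
$$\theta=\begin{pmatrix}1&1\\0&-2\end{pmatrix}.$$
Its Alexander module is $\Lambda/(t-2)(2t-1)$, and its Levine--Tristram signatures vanish.
Let $E_R$ be its exterior, $\pi=\pi_1(E_R)$, and $\mu\in\pi$ a meridian. We regard $\Lambda$ as a subring of $\Z[\pi]$ via $t\mapsto\mu$.

The knot $R$ bounds a ribbon disc whose exterior has fundamental group $\langle a,t\mid tat^{-1}=a^2\rangle$, see~\cite{FT}.
Since $R$ is invertible, it bounds a second such disc for which the meridian is inverted.
We thus have ribbon discs $D_+$ and $D_-$ and surjections onto the groups of their exteriors,
$$\varphi_\pm\colon\pi\to\Gamma_\pm=\Z[1/2]\rtimes\langle t\rangle,\qquad \varphi_\pm(\mu)=t,$$
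where $t$ acts on $\Z[1/2]$ as multiplication by $2^{\pm1}$.

Let $G_\pm=\F\rtimes\langle t\rangle$, with $t$ again acting by $2^{\pm1}$. It contains $\F\times\langle t^3\rangle$ with index three.
Let $\rho^\pm\colon G_\pm\to U(3)$ be induced from the character
\begin{equation}
\label{character}
(x,t^{3j})\mapsto \zeta_7^x z^{3j}
\end{equation}
of this subgroup, where $\zeta_7$ is a primitive seventh root of unity.
For $s\in\F$, let $p_s\colon\Gamma_\pm\to G_\pm$ fix $t$ and send $x\in\Z[1/2]$ to $sx$ modulo $7$. Set
$$\rho^\pm_s=\rho^\pm\circ p_s\circ\varphi_\pm\colon\pi\to U(3).$$
The representation $\rho_0^\pm$ is abelian. For $s\neq0$, the representation $\rho^\pm_s$ is irreducible, because $t$ cyclically permutes three distinct characters of $\F$.
In all cases $\rho_s^\pm(\mu)^3=z^3I_3$.

\subsection{Immersed discs}
A Seifert matrix $A$ is \emph{Alexander-trivial} if $\det(A-tA^\top)$ is a unit of $\Lambda$.
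We reach such matrices by algebraic unknotting~\cite{Mu,BF}.
On a Seifert surface of a knot, any primitive cohomology class $w$ is dual to a properly embedded arc.
Inserting a full twist into the band with this cocore adds $\pm w\otimes w$ to the Seifert form.
On the boundary, this is one crossing change, and the two signs give crossing changes of opposite signs.

\begin{example}
\label{twists}
Let $a^*,b^*$ be dual to the basis in which $\theta$ is written. Subtracting $a^*\otimes a^*$ from $\theta$ yields the Alexander-trivial matrix
$$\begin{pmatrix}0&1\\0&-2\end{pmatrix}.$$
On the Seifert surface of $2R$, take the primitive classes $w_1=b_1^*+b_2^*$ and $w_2=b_1^*-b_2^*$. Then
$$w_1\otimes w_1+w_2\otimes w_2=2\,b_1^*\otimes b_1^*+2\,b_2^*\otimes b_2^*.$$
Hence two successive twists turn $\theta\oplus\theta$ into the Alexander-trivial matrix
$$\begin{pmatrix}1&1\\0&0\end{pmatrix}\oplus\begin{pmatrix}1&1\\0&0\end{pmatrix}.$$
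So $R$ becomes a knot with trivial Alexander polynomial after one crossing change, and $2R$ does so after two crossing changes of the opposite sign.
\end{example}

From now on, fix $k$ and $l$ as in Theorem~\ref{main}, and write $m_+=k$ and $m_-=l$.

\begin{prop}
\label{immersed}
The knot $m_\pm R$ bounds an immersed disc $A_\pm\subset B^4$, with exterior $U_\pm$, such that the following hold.
\begin{enumerate}
\item The disc $A_\pm$ has $m_\pm$ double points, all of one sign. The signs for $A_+$ and $A_-$ are opposite.
\item The group $\pi_1(U_\pm)$ is infinite cyclic, generated by a meridian.
\item There are $m_\pm$ classes in $\pi_2(U_\pm)$ whose Gram matrix $Q_\pm(t)$ is definite at every transcendental $\omega\in U(1)$, with a sign that does not depend on $\omega$.
\item The matrix $Q_\pm$ is of the form $P_\pm+P_\pm^*$ with $P_\pm$ a matrix over $\Lambda$.
\end{enumerate}
\end{prop}

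\begin{proof}
Take the trace of the crossing changes of Example~\ref{twists}, using that $l$ is even, and cap it off with a disc from (F1). This gives (1).
The group of the complement of the trace is a quotient of the knot group at either end, which gives (2).

We drop the subscripts. By Lemma~\ref{rank}, the $\Lambda$-module $\pi_2(U)=H_2(U;\Lambda)$ has rank $\chi(U)=m$.
Choose $m$ independent classes. They form a basis of $H_2(U;\C_\omega)$ for every transcendental $\omega$.

The link of a double point consists of two oppositely oriented fibres of a Hopf fibration.
Replace a ball around each double point by the associated disc bundle over $S^2$, and the two sheets by two fibres.
The result is a null-homologous embedded disc in a punctured sum of $m$ copies of $\C P^2$. These copies all have the same orientation, by (1).
The exterior $U'$ of this disc therefore has signature $\varepsilon m$ for some $\varepsilon=\pm1$, and its boundary is the zero-surgery on $mR$.
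The difference between the $\omega$-twisted and the ordinary signature of $U'$ is a Levine--Tristram signature of $mR$, see for instance~\cite{Po}, so it is zero.

Now $U'$ is obtained from $U$ by attaching copies of $S^1\times I\times D^2$ along $S^1\times I\times S^1$, where the first factor is a meridian. All these spaces are $\C_\omega$-acyclic.
So $U$ has twisted signature $\varepsilon m$ as well, which proves (3).

Finally, $Q(1)=0$ because $U\subset B^4$. Each diagonal entry of $Q$ is symmetric, so its constant coefficient is even. This gives (4).
\end{proof}

\section{Proof of Theorem 1}

We obtain $K$ from $R$ by surgery along a link whose linking matrix over $\Z[\pi]$ is built from $Q_+$ and $Q_-$.
The first two lemmas provide the matrix and the link. Proposition~\ref{upper} then gives the upper bound, and Proposition~\ref{lower} the lower bound.

\begin{lem}
\label{matrix}
There is a $2m_\pm\times m_\pm$ matrix $M_\pm$ over $\Z[\pi]$ with $\varphi_\mp(M_\pm)=0$ such that, for
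$$B_\pm=H_{m_\pm}-M_\pm Q_\pm M_\pm^*,$$
the matrices $\rho^\pm_s(B_\pm)$ with $s\ne0$ are definite, with a sign that does not depend on $s$.
\end{lem}

\begin{proof}
We treat the upper sign; the other case is symmetric.
Choose one representation from each isomorphism class among the $\rho_s^+$ with $s\neq0$.
Together they define a ring homomorphism from $\Z[\pi]$ to a product $\mathcal A$ of copies of $\mathrm{Mat}_3(\C)$.
The closure of its image contains the powers of the scalar $z^3$, hence the unit circle, hence all complex scalars.
The chosen representations are irreducible and pairwise non-isomorphic, so this closure is all of $\mathcal A$.

Let $J$ be the kernel of $\varphi_-\colon\Z[\pi]\to\Z[\Gamma_-]$. The closure of its image is a two-sided ideal of $\mathcal A$.
Let $\gamma\in[\pi,\pi]$ represent $2t-1$ times a generator of the Alexander module.
Then $\varphi_-(\gamma)$ is trivial, whereas $\varphi_+(\gamma)$ is three times a unit of $\Z[1/2]$ and so is non-zero modulo $7$.
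Thus $\gamma-1\in J$ has non-zero image in every factor of $\mathcal A$. It follows that the image of $J$ is dense.

The eigenvalues of $\rho_s^+(\mu)$ are transcendental. By Proposition~\ref{immersed}, the $3k\times3k$ matrices $\rho_s^+(Q_+)$ are therefore definite of one sign $\varepsilon$.
Let $\Pi$ be the orthogonal projection onto the $\varepsilon$-eigenspace of $H_k\otimes I_3$, which has dimension $3k$.
In each factor of $\mathcal A$ there is a complex $6k\times3k$ matrix $M$ with $M\rho_s^+(Q_+)M^*=2\varepsilon\Pi$. For this matrix,
$$H_k\otimes I_3-M\rho^+_s(Q_+)M^*=-\varepsilon I_{6k}.$$
Definiteness is an open condition, so a sufficiently close simultaneous approximation $M_+$ with entries in $J$ has the required property.
\end{proof}

Set $B=B_+\oplus B_-$ and $H=H_k\oplus H_l$. By construction,
\begin{equation}
\label{images}
\varphi_+(B)=\varphi_+(B_+)\oplus H_l,\qquad \varphi_-(B)=H_k\oplus\varphi_-(B_-).
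\end{equation}
The abelianisation $\Z[\pi]\to\Lambda$ factors through both $\varphi_+$ and $\varphi_-$, so it sends $B$ to $H$.

Let $L\subset E_R$ be a framed link whose components are null-homotopic and joined to the base point by paths.
Its \emph{trace} $C$ is the result of attaching 2-handles to $E_R\times[0,1]$ along $L\times\{1\}$. We have $\pi_1(C)=\pi$.
The cores of the handles together with null-homotopies form the \emph{handle spheres} in $C$.
The following lemma is a variant of Levine's realisation procedure~\cite{Le}.

\begin{lem}
\label{link}
There is such a link $L$ whose handle spheres have Gram matrix $B$, and which is isotopic in $S^3$ to a split union of $k+l$ zero-framed Hopf links.
\end{lem}

\begin{proof}
Begin with $k+l$ zero-framed Hopf links in disjoint small balls in $E_R$, with Gram matrix $H$.
By Proposition~\ref{immersed}(4), we have $B-H=P+P^*$ for a matrix $P$ with entries in the augmentation ideal.
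Since $\mu$ normally generates $\pi$, this ideal is additively generated by the elements $y=u(1-\mu)v$ with $u,v\in\pi$.
So it is enough to add $\pm y$ to an entry $(i,j)$ and $\pm\bar y$ to the entry $(j,i)$ without changing the framed link in $S^3$. Here $i=j$ is allowed.

By an isotopy in $E_R$, pull thin fingers out of the components $L_i$ and $L_j$ until they contain two parallel strands with $R$ passing once between them.
Insert a full twist of these two strands on one side of $R$, and the opposite full twist on the other side.
If we forget $R$, the twists cancel.
In $E_R$, they are two crossing changes of opposite signs whose double point loops are $uv$ and $u\mu v$. The elements $u$ and $v$ can be prescribed by the choice of the fingers.
A crossing change with double point loop $h$ adds $\pm h$ to the entry $(i,j)$ and $\pm h^{-1}$ to the entry $(j,i)$, if the framings are carried along.
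So the Gram matrix changes as required, and exchanging the two twists gives the other sign.
\end{proof}

Surgery along $L$ yields $S^3$ again. We define $K$ to be the image of $R$ in this 3-sphere.

The trace $C$ is also obtained from $E_K\times[0,1]$ by attaching 2-handles. Hence $\pi_1(E_K)$ surjects onto $\pi$, and $H_2(C,E_K;\Lambda)$ is free on the cocores of the original handles.
The coordinates of the handle spheres in this basis are given by the abelianisation $H$ of $B$, which is invertible.
So $H_2(C;\Lambda)\to H_2(C,E_K;\Lambda)$ is onto, and $\pi_1(E_K)\to\pi$ induces an isomorphism of Alexander modules.

\begin{prop}
\label{upper}
The knot $(m_\pm+1)K$ bounds an immersed disc in $B^4$ with exactly $m_\pm$ double points, of the same sign as those of $A_\pm$.
\end{prop}

\begin{proof}
Write $m=m_\pm$. The boundary connected sum $A_\pm\natural D_\pm$ is an immersed disc with boundary $(m+1)R$.
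Its exterior is the union of the two exteriors along a neighbourhood of a meridian, so it has fundamental group $\Gamma_\pm$.
The group $\pi$ of each of the first $m$ summands maps to $\Gamma_\pm$ by abelianisation, and that of the last summand maps by $\varphi_\pm$.

The summands lie in disjoint balls. Place a copy of $L$ in each of these balls and attach 2-handles to $B^4$ along all the copies.
The result $X$ is a punctured sum of $r=(m+1)(k+l)$ copies of $S^2\times S^2$, and our disc now has boundary $(m+1)K\subset\partial X=S^3$.
Its exterior $W\subset X$ still has fundamental group $\Gamma_\pm$.

Handle spheres of different summands are disjoint.
By~\eqref{images}, the Gram matrix of all $2r$ handle spheres is a block sum of copies of $H_k$ and $H_l$ and of one exceptional block $\varphi_\pm(B_\pm)$.
Let $S$ be the column of the $2m$ spheres in the exceptional block.
Let $T$ be the column of the $m$ classes from Proposition~\ref{immersed}(3). They lie in the interior of $U_\pm$, so they are orthogonal to all handle spheres.
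Replace $S$ by $S+\varphi_\pm(M_\pm)T$. The new classes have Gram matrix
$$\varphi_\pm\bigl(B_\pm+M_\pm Q_\pm M_\pm^*\bigr)=H_m.$$
After reordering, we have $2r$ classes in $\pi_2(W)$ with Gram matrix $H_r$.

Apply (F2) in $W$ and perform surgery on the resulting $r$ spheres. This does not touch the immersed disc.
Because of the dual spheres, the new ambient manifold is simply connected. It has Euler characteristic $\chi(X)-2r=1$ and boundary $S^3$.
It is therefore contractible, and by (F3) it is $B^4$.
\end{proof}

\begin{prop}
\label{lower}
If $nK$ bounds a locally flat surface $F\subset B^4$ of genus $g$, then
$$n\le 2g+\frac gk+\frac gl.$$
\end{prop}

\begin{proof}
Let $\Sigma$ be the threefold cyclic cover of $S^3$ branched along $nK$. Let $Y$ be the threefold cyclic cover of $B^4$ branched along $F$, so that $\partial Y=\Sigma$.

\textit{Step 1: many characters extend over $Y$.}
Each summand $K$ contributes
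$$\Lambda/\bigl((t-2)(2t-1),\,t^2+t+1\bigr)\cong\F[t]/(t-2)\oplus\F[t]/(2t-1)$$
to $H_1(\Sigma)$. The $\F$-valued characters of this group have a basis $\kappa_+,\kappa_-$, where $\kappa_\pm$ is induced by $\varphi_\pm$ and reduction modulo $7$.
So the character group of $H_1(\Sigma)\cong\F^{2n}$ is the sum of two eigenspaces of the deck transformation,
$$\mathcal E_\pm=\{(s_1\kappa_\pm,\dots,s_n\kappa_\pm)\mid s_i\in\F\}.$$

As the degree of the cover is prime, $H_1(Y)$ and $H_3(Y)$ are finite. Since $\chi(Y)=1+4g$, the group $H_2(Y,\Sigma)$ has rank $4g$.
Let $\mathcal P=\partial H_2(Y,\Sigma)$ be the kernel of $H_1(\Sigma)\to H_1(Y)$, and let $\mathcal P_0\subset\mathcal P$ be the image of the torsion subgroup of $H_2(Y,\Sigma)$.
Then $\dim\mathcal P-\dim\mathcal P_0\le4g$.
For a torsion class $\xi$, the linking number of $\partial\xi$ with $x\in H_1(\Sigma)$ equals, up to sign, the linking number in $Y$ of $\xi$ with the image of $x$.
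So $\mathcal P_0$ and $\mathcal P$ are orthogonal for the non-singular linking form of $\Sigma$, and $\dim\mathcal P+\dim\mathcal P_0\le2n$.
Adding the two inequalities gives $\dim\mathcal P\le n+2g$.

The annihilator of $\mathcal P$ is invariant under the deck transformation. It therefore splits as $\mathcal C_+\oplus\mathcal C_-$ with $\mathcal C_\pm\subset\mathcal E_\pm$, and
\begin{equation}
\label{dimension}
\dim\mathcal C_++\dim\mathcal C_-\ge n-2g.
\end{equation}
A subspace of $\F^n$ of dimension $d$ projects onto some $d$ of the coordinates, so it contains a vector with at least $d$ non-zero entries.
Fix a sign and a character $\kappa=(s_1\kappa_\pm,\dots,s_n\kappa_\pm)\in\mathcal C_\pm$ with exactly $w$ non-zero entries.
By~\eqref{dimension}, it suffices to prove $m_\pm w\le g$.

\textit{Step 2: the exterior of $F$.}
Since $\kappa$ vanishes on $\mathcal P$, the character $\zeta_7^\kappa$ extends to a character $\psi\colon H_1(Y)\to U(1)$ of order a power of $7$.
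A loop in the branch set is fixed by the deck transformation. Three times its class is thus the transfer of a class in $H_1(B^4)=0$, and $\psi$ is trivial on it.

Let $W$ be the exterior of $F$. Write $\partial W=E_{nK}\cup(F\times S^1)$, with the framing for which the curves on $F$ are null-homologous in $W$.
Restrict $\psi$ to $W_3\subset Y$. It is trivial on the preimage of $F\times S^1$.
Set $\alpha=\psi z^e$. Since $\chi(W)=2g$, Lemma~\ref{rank} bounds the twisted signature:
\begin{equation}
\label{small}
|\sigma_\alpha(W_3)|\le6g.
\end{equation}

\textit{Step 3: a second filling.}
Take the boundary connected sum of $n$ copies of $D_\pm$, and its connected sum with an unknotted closed surface of genus $g$.
Attach 2-handles to $B^4$ along $n$ copies of $L$, as in the proof of Proposition~\ref{upper}.
We obtain a surface of genus $g$ with boundary $nK$ in a punctured sum $X$ of copies of $S^2\times S^2$.
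Its exterior $V$ has $H_1(V)=\Z$ and $\chi(V)=2g+2n(k+l)$.
We identify $\partial V$ with $\partial W$ by the identity on $E_{nK}$ and by matching the null-homologous framings on the rest.

The group $\pi_1(V)$ consists of $n$ copies of $\Gamma_\pm$ amalgamated along $\langle t\rangle$.
The maps $p_{s_i}$ combine to a homomorphism $\pi_1(V)\to G_\pm$, and~\eqref{character} defines a character $\alpha'=\psi'z^e$ of $\pi_1(V_3)$.
The character $\psi'$ equals $\zeta_7^\kappa$ on the preimage of $E_{nK}$.
It is trivial on the preimage of $F\times S^1$, because the curves on the unknotted handles are null-homotopic in $V$.
Hence $\alpha$ and $\alpha'$ agree on the common boundary.

The homology of $V_3$ twisted by $\alpha'$ is that of $V$ twisted by the induced representation, which is the pullback of $\rho^\pm$.
The exterior of the unknotted surface contains $2g$ spheres whose Gram matrix is the sum of $g$ copies of
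$$\Theta=\begin{pmatrix}0&t-1\\t^{-1}-1&0\end{pmatrix},$$
see~\cite{CP}. Together with the handle spheres, they give $3\chi(V)$ classes in $H_2(V_3;\C_{\alpha'})$ with intersection matrix
$$\rho^\pm(\Theta)^{\oplus g}\oplus\rho^\pm_{s_1}(B)\oplus\dots\oplus\rho^\pm_{s_n}(B).$$
The matrix $\rho^\pm(\Theta)$ is non-singular of signature zero, and so is $\rho_0^\pm(B)=H\otimes I_3$.
For $s\ne0$, Lemma~\ref{matrix} and~\eqref{images} show that $\rho_s^\pm(B)$ is non-singular, and that its signature has absolute value $6m_\pm$ and a sign independent of $s$.
By Lemma~\ref{rank}, our classes form a basis. Therefore
\begin{equation}
\label{large}
|\sigma_{\alpha'}(V_3)|=6m_\pm w.
\end{equation}

\textit{Step 4: comparison.}
We have $\sigma(W)=0$ because $W\subset B^4$. We have $\sigma(V)=\sigma(X)=0$ because the handle spheres lie in $V$ and generate $H_2(X)$.
So the closed manifold $Z=W\cup-V$ has signature zero, and so does its threefold cover $Z_3=W_3\cup-V_3$.

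The characters $\alpha$ and $\alpha'$ glue to a character of $\pi_1(Z_3)$ that factors through a group $\Z/7^j\times\Z$.
This group has no rational homology in degree four, so a multiple of $Z_3$ is bordant over it to a manifold with trivial coefficients.
The twisted signature of $Z_3$ thus equals the ordinary one, which is zero.
By Novikov additivity, $\sigma_\alpha(W_3)=\sigma_{\alpha'}(V_3)$.
Now~\eqref{small} and~\eqref{large} give $m_\pm w\le g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The inequality is Proposition~\ref{lower}.
For the equality, note that $N=l(k+1)+k(l+1)$. By Proposition~\ref{upper}, the knot $NK$ bounds an immersed disc with $kl$ positive and $kl$ negative double points.
A tube along an arc in the surface removes two double points of opposite signs, keeps the surface oriented and raises its genus by one.
Hence $g_4(NK)\le kl$, and subadditivity covers the multiples of $N$.
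\end{proof}

\begin{proof}[Proof of Corollary~\ref{denominators}]
The values $l/(3l+1)$ for $k=1$ converge to $1/3$, which is the value for $k=l=2$.

Write $q=2^aq'$ with $q'$ odd. Choose positive integers $k$ and $l$ with $k\equiv l\equiv-1$ modulo $q'$, and with $k\equiv2$ and $5l\equiv-2$ modulo $2^{a+2}$.
Then $k$ and $l$ are twice odd numbers and are coprime to $q'$, while $N$ is divisible by $4q$.
So the denominator of $kl/N$ in lowest terms is $cq$ for some integer $c$, and $\gst(cK)=c\,\gst(K)$ has denominator $q$.
\end{proof}

\section{Smaller values and the smooth category}

The smallest value given by Theorem~\ref{main} is $2/7$.
In Proposition~\ref{upper}, each immersed disc absorbs only one further summand. With two, the fundamental group would be an amalgam of two copies of $\Gamma_\pm$. This group is not solvable, so (F2) would not apply.
We do not know whether this restriction reflects a real obstruction.

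\begin{que}
Does $\gst$ take arbitrarily small positive values?
\end{que}

Proposition~\ref{lower} holds in particular for smooth surfaces. The upper bound depends on Freedman's theorems, and we have no smooth substitute for it.

\begin{que}
Can the link $L$ be chosen so that the stable smooth 4-genus of $K$ is less than $1/2$?
\end{que}

\end{document}
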